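\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\newcommand{\M}{\mathcal{M}}
\newcommand{\SU}{\mathsf{SU}}
\newcommand{\SL}{\mathsf{SL}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gap}{gap}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newcommand{\norm}[1]{\left\| #1 \right\|}
\newcommand{\opnorm}[1]{\left\| #1 \right\|_{\rm op}}
\newcommand{\inner}[2]{\left\langle #1, #2 \right\rangle}

\title{Small representations that control the spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
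Suppose that a bounded set of generators of a finite group contains an element $h$, and expands on $O(\sqrt{\log |C|})$-tuples from the conjugacy class $C$ of $h$. We show that it then has a constant spectral gap in every irreducible representation whose normalized character at $h$ is bounded away from $1$. The argument extends to compact groups. It follows that two Haar-random unitaries, together with two fixed gates on one qubit, have a spectral gap in \emph{all} nontrivial irreducible representations of $\SU(N)$ that is independent of $N$. Similarly, two random permutations, together with a bounded number of fixed permutations that move only $n^{1-\Omega(1)}$ points, turn $S_n$ into an expander.
\end{abstract}

\section{Introduction}

By the theorem of Alon and Roichman~\cite{AR94}, $O(\log |G|)$ random elements of a finite group $G$ have a spectral gap in all of its nontrivial irreducible representations at once. Wigderson asked whether a constant number suffices for any one such representation. Lovett, Moore, and Russell~\cite{LMR15} showed that it does not, and Zhao~\cite{Zhao17} showed that even the best choice of a constant number of elements can fail.

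These counterexamples have bounded exponent, and they do not address the two families in which a positive answer is most wanted. One is the symmetric groups, where the question is whether bounded-degree random Cayley graphs expand~\cite{Lub12,BGGT15}. The other is the unitary groups, where it is the spectral gap problem for Haar-random tuples~\cite{GJS99}. For finite simple groups of Lie type of bounded rank, two random elements are enough~\cite{BG08,BGGT15}. For $S_n$ and $\SU(N)$, strong convergence theorems show that two random elements are enough in \emph{small} representations, namely short tensor powers of the defining one~\cite{BC24,MdlS24,Cas24}.

This suggests a general question: \emph{when does a spectral gap in small representations force a spectral gap in all of them?} We show that it does, with only a constant loss, once the generating set contains a modest piece of structure. Our main results are the following.

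\begin{itemize}
\item Let $\nu$ be a symmetric probability measure on an arbitrary finite group, and let $h$ be an element with conjugacy class $C$. For $w=O(\sqrt{\log |C|})$ and every irreducible representation $\rho$,
\[
\gap(\nu;\rho) \;=\; \Omega\left( \min\bigl\{\nu(h),\ \gap(\nu;C^w)\bigr\}\cdot \frac{\beta}{\log (4/\beta)}\right),
\qquad \beta = 1-\frac{\re \chi_\rho(h)}{\chi_\rho(1)} \, .
\]
See Theorem~\ref{thm:finite}. For example, a bounded generating set of $\SL_n(\F_2)$ containing a transvection gives an expander as soon as it expands on $O(\sqrt n)$-tuples of transvections.

\item Let $U_1,U_2$ be Haar-random elements of $\SU(N)$, with $N$ even, and adjoin the Hadamard and $\pi/8$ gates on a single qubit. With probability tending to $1$, these four elements have a spectral gap bounded below by an absolute constant, simultaneously in all nontrivial irreducible representations. Moreover, in all of these representations the fixed spaces of $U_1$ and $U_2$ are at an angle bounded away from zero. See Theorem~\ref{thm:unitary} and Corollary~\ref{cor:haar}.

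\item Two random permutations, together with a fixed set of $O(1)$ permutations supported on $n^{1-\theta}$ points, give an expanding Cayley graph of $S_n$ with probability tending to $1$. Here $\theta>0$ is an absolute constant. See Theorem~\ref{thm:sym} and Corollary~\ref{cor:perm}.
\end{itemize}

The number $\beta$ is the spectral gap of the walk generated by the whole class $C$ and its inverses. The usual way to transfer such a gap to another generating set is the comparison method of Diaconis and Saloff-Coste~\cite{DSC93}, which Helfgott, Seress, and Zuk~\cite{HSZ15} combined with expansion on tuples. One writes the conjugates of $h$ as words and pays a power of their length. With a bounded number of generators this length is $\Omega(\log|C|)$, so the method cannot give a constant. The conjugation arguments of~\cite{ALW01,Kas07,Lub11} avoid the loss, but they need a spectral gap on the entire group of conjugators. We need one only on short tuples.

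Other results in which small representations control large ones include the proof of Aldous' conjecture for sets of transpositions~\cite{CLR10}, its analogue for conjugacy classes~\cite{PP20}, and Varj\'u's theorem for a fixed compact group~\cite{Var13}, which loses a power of the logarithm of the dimension. Recently, Baer and Haah~\cite{BH26} proved constant gaps for particular random circuits, and Anshu et al.~\cite{ABHHT26} constructed explicit expanders on the unitary group. Theorem~\ref{thm:unitary} assumes no circuit structure beyond rotations of one qubit.

Our strategy is to show that an almost invariant vector looks like the maximally mixed state to every observable of low degree. If some observable sees a constant bias, we alternately square it and average it over conjugates. Each round doubles its degree, but raises its $2$-norm to the eighth power while keeping the bias. After a few rounds the $2$-norm is too small for an operator of that degree to have any bias at all.

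We do not prove that the random elements \emph{alone} have a spectral gap in $S_n$ or $\SU(N)$. The fixed elements supply the initial bias, and our argument has no substitute for them.

\subsection*{Notation and the action on operators}

Throughout, $G$ is a compact group, possibly finite, and representations are continuous, unitary, and finite-dimensional. Let $\nu$ be a probability measure on $G$ that is \emph{symmetric}, that is, invariant under inversion. For a representation $\rho$, set $\Delta_\rho(\nu)=\one-\int\rho(g)\,d\nu(g)$. This operator is self-adjoint, and
\begin{equation}\label{eq:dirichlet}
\inner{v}{\Delta_\rho(\nu)v}=\frac12\int \norm{\rho(g)v-v}^2 d\nu(g) \, .
\end{equation}
We write $\gap(\nu;\rho)$ for its least eigenvalue on the orthogonal complement of the $G$-fixed vectors, or $2$ if that complement is zero. This depends only on the set of nontrivial irreducible constituents of $\rho$. For a finite $G$-set $X$, which need not be transitive, $\gap(\nu;X)$ refers to the permutation representation $\C[X]$. Finally, $\gap(\nu)$ is the infimum of $\gap(\nu;\rho)$ over all $\rho$.

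For a closed subgroup $H$, let $\Pi_H$ be the projection onto the $H$-fixed vectors. We say that $\nu$ \emph{$\kappa$-dominates} $H$ if, in every representation of $G$,
\[
\Delta_\rho(\nu)\geq \kappa\,(\one-\Pi_H) \, .
\]
By~\eqref{eq:dirichlet}, if $\nu\geq a\mu$ then $\Delta_\rho(\nu)\geq a\Delta_\rho(\mu)$. In particular, if $\mu$ is supported on $H$ and has gap $\kappa_0$ as a measure on $H$, then $\nu$ $(a\kappa_0)$-dominates $H$ and all of its closed subgroups.

Now let $\rho$ be irreducible of dimension $d$. For an operator $B$ on its space, put
\[
\tau(B)=\frac{\tr B}{d} \qquad\text{and}\qquad \norm{B}_p=\tau\bigl(|B|^p\bigr)^{1/p} \, .
\]
The group acts on operators by $B\mapsto\rho(g)B\rho(g)^{-1}$, preserving each of these norms. By Schur's lemma, the fixed operators are the scalars. If $W$ is a $G$-invariant space of operators containing $\one$, we let $W^w$ be the span of all products of $w$ elements of $W$. These spaces are invariant and increase with $w$, and $\dim W^w\leq(\dim W)^w$. We regard them as representations of $G$ with the norm $\norm{\cdot}_2$.

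\section{Remarks on averaging over conjugates}

Fix an irreducible $\rho$ and a symmetric $\nu$, and write $\Delta=\Delta_\rho(\nu)$. The continuous-time walk $\nu_t=e^{-t}\sum_{j\geq 0} t^j\nu^{*j}/j!$ is a symmetric probability measure with $\int\rho\,d\nu_t=e^{-t\Delta}$. Define
\[
\M_t(B)=\int\rho(g)B\rho(g)^{-1}\,d\nu_t(g) \, .
\]
This map preserves invariant subspaces, traces, and self-adjointness, and it contracts every $\norm{\cdot}_p$. Hence
\begin{equation}\label{eq:contract}
\norm{\M_t(B)-\tau(B)\one}_p\leq 2\norm{B}_p \, .
\end{equation}
If $B$ lies in an invariant space $W\ni\one$ with $\gap(\nu;W)\geq\gamma$, then also
\begin{equation}\label{eq:decay}
\norm{\M_t(B)-\tau(B)\one}_2\leq e^{-\gamma t}\norm{B}_2 \, ,
\end{equation}
since $B-\tau(B)\one$ is the component of $B$ orthogonal to the fixed operators.

We need two further facts, both standard. The first is a form of the Kadison--Schwarz inequality. It is useful to us because it remains informative for $t$ much larger than $1/\eps$.

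\begin{lemma}\label{lem:jensen}
Let $v$ be an eigenvector of $\Delta$ with eigenvalue at most $\eps$. If $B\geq0$, then for all $t\geq 0$,
\[
\inner{v}{\M_t(B)v}\geq e^{-2\eps t}\inner{v}{Bv} \, .
\]
\end{lemma}
\begin{proof}
By convexity of the squared norm,
\[
\inner{v}{\M_t(B)v}=\int\bigl\|B^{1/2}\rho(g)^{-1}v\bigr\|^2d\nu_t(g)\geq\bigl\|B^{1/2}e^{-t\Delta}v\bigr\|^2\geq e^{-2\eps t}\inner{v}{Bv} \, .\qedhere
\]
\end{proof}

The second bounds the operator norm by the $2$-norm with no reference to the dimension of $\rho$.

\begin{lemma}\label{lem:sup}
If $B$ lies in an invariant space $W$, then $\opnorm{B}\leq\sqrt{\dim W}\,\norm{B}_2$.
\end{lemma}
\begin{proof}
We may assume that $\norm{B}_2=1$ and extend $B$ to an orthonormal basis $\{B_j\}$ of $W$. The sum $\sum_jB_j^*B_j$ is the same for every orthonormal basis, so it is fixed by $G$ and is therefore a scalar. Applying $\tau$ shows that the scalar is $\dim W$. Thus $B^*B\leq(\dim W)\one$.
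\end{proof}

\section{Almost invariant vectors have no bias}

The following theorem is the heart of the paper. The eigenvalue threshold $\eps$ in it depends on neither $\dim W$ nor $\dim\rho$.

\begin{theorem}\label{thm:main}
Let $\rho$ be irreducible, and let $W\ni\one$ be an invariant space of operators of dimension at most $D$, where $D\geq3$. Suppose that $\gap(\nu;W^w)\geq\gamma>0$ for some integer $w\geq2\sqrt{\ln D}$. Let $M\geq 1$, and let $B\in W$ satisfy
\[
B\geq0 \, ,\qquad \tau(B)\leq1 \, ,\qquad \norm{B}_p\leq Mp^2\quad\text{for all integers $p\geq1$.}
\]
Let $0<\delta\leq1$. If $v$ is a unit eigenvector of $\Delta_\rho(\nu)$ with eigenvalue at most
\[
\eps=\frac{\gamma\delta}{16\ln(8M/\delta)} \, ,
\]
then $\inner{v}{Bv}<\tau(B)+\delta$.
\end{theorem}

\begin{proof}
Suppose instead that $\inner{v}{Bv}\geq\tau(B)+\delta$. Put $K=\ln(8M/\delta)$ and $K_i=8^iK$. Since $K>2$, we have
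\begin{equation}\label{eq:constants}
K_i\geq2^{i+1}\qquad\text{and}\qquad \frac{\gamma}{\eps}=\frac{16K}{\delta}\geq32 \, .
\end{equation}
Let $s$ be the least integer with $2^s\geq\sqrt{\ln D}$, so that $s\geq1$ and $2^s\leq w$. For $0\leq i\leq s$ we construct self-adjoint operators $E_i\in W^{2^i}$ such that
\begin{enumerate}
\item[(a)] $\inner{v}{E_iv}\geq1$;
\item[(b)] $\norm{E_i}_2\leq e^{-K_i}$;
\item[(c)] $\norm{E_i}_p\leq e^{K_i}p^{2^{i+1}}$ for all integers $p\geq1$.
\end{enumerate}

\paragraph{The first operator} Let $t=2K/\gamma$ and
\[
E_0=\frac2\delta\bigl(\M_t(B)-\tau(B)\one\bigr) \, .
\]
Here $2\eps t=\delta/4$ and $\tau(B)+\delta\leq2$. Lemma~\ref{lem:jensen} therefore gives
\[
\inner{v}{\M_t(B)v}\geq\Bigl(1-\frac\delta4\Bigr)\bigl(\tau(B)+\delta\bigr)\geq\tau(B)+\frac\delta2 \, ,
\]
which is (a). By~\eqref{eq:decay}, $\norm{E_0}_2\leq(2/\delta)\,e^{-2K}\cdot4M=e^{-K}$. By~\eqref{eq:contract}, $\norm{E_0}_p\leq(4M/\delta)p^2\leq e^Kp^2$.

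\paragraph{Squaring and averaging} Given $E_i$ with $i<s$, let $t=K_i/(2\eps)$ and
\[
E_{i+1}=2e^{K_i}\bigl(\M_t(E_i^2)-\tau(E_i^2)\one\bigr)\in W^{2^{i+1}} \, .
\]
The operator $E_i^2$ is positive semidefinite, and $\inner{v}{E_i^2v}\geq\inner{v}{E_iv}^2\geq1$. By Lemma~\ref{lem:jensen} and (b),
\[
\inner{v}{E_{i+1}v}\geq2e^{K_i}\bigl(e^{-K_i}-e^{-2K_i}\bigr)\geq1 \, .
\]
Next, (c) and~\eqref{eq:constants} give $\norm{E_i}_4\leq e^{K_i}4^{K_i}\leq e^{3K_i}$, and~\eqref{eq:constants} gives $\gamma t\geq16K_i$. As $E_i^2\in W^w$, we may apply~\eqref{eq:decay} to obtain
\[
\norm{E_{i+1}}_2\leq2e^{K_i}e^{-16K_i}\norm{E_i}_4^2\leq2e^{-9K_i}\leq e^{-K_{i+1}} \, .
\]
Similarly $\norm{E_i}_{2p}\leq e^{K_i}2^{K_i}p^{2^{i+1}}\leq e^{2K_i}p^{2^{i+1}}$, so by~\eqref{eq:contract},
\[
\norm{E_{i+1}}_p\leq4e^{K_i}\norm{E_i}_{2p}^2\leq4e^{5K_i}p^{2^{i+2}}\leq e^{K_{i+1}}p^{2^{i+2}} \, .
\]
This establishes (a), (b), and (c) for $i+1$.

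\paragraph{The contradiction} The operator $E_s$ lies in an invariant space of dimension at most $D^{2^s}$, and $K_s=2^s4^sK\geq2^{s+1}\ln D$. By (a), (b), and Lemma~\ref{lem:sup},
\[
1\leq\opnorm{E_s}\leq D^{2^{s-1}}e^{-K_s}<1 \, .\qedhere
\]
\end{proof}

\section{Comparison with a conjugacy class}

We first apply Theorem~\ref{thm:main} to an arbitrary finite group. Below, $G$ acts on $C^w$ by simultaneous conjugation.

\begin{theorem}\label{thm:finite}
Let $\nu$ be a symmetric probability measure on a finite group $G$, and let $h\in G$ have conjugacy class $C$. Put $w=\lceil2\sqrt{\ln(3|C|)}\rceil$ and $\gamma=\gap(\nu;C^w)$. If $\rho$ is irreducible and $\beta=1-\re\chi_\rho(h)/\chi_\rho(1)$ is positive, then
\[
\gap(\nu;\rho)\geq\min\left\{\frac{\nu(h)\,\beta}{2},\ \frac{\gamma\,\beta}{64\ln(32/\beta)}\right\} \, .
\]
\end{theorem}

\begin{proof}
We may assume that $\nu(h)$ and $\gamma$ are positive. Let $W$ be spanned by $\one$ and the operators $\rho(g)^{\pm1}$ with $g\in C$, so that $\dim W\leq3|C|$. The space $W^w$ is the sum of the images of $\C[C^w]$ under the equivariant maps
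\[
(g_1,\ldots,g_w)\mapsto\rho(g_1)^{e_1}\cdots\rho(g_w)^{e_w} \, ,\qquad e\in\{-1,0,1\}^w \, .
\]
Every constituent of $W^w$ therefore occurs in $\C[C^w]$, and $\gap(\nu;W^w)\geq\gamma$.

Let $B=\bigl(2\cdot\one+\rho(h)+\rho(h)^{-1}\bigr)/4$. Then $0\leq B\leq\one$ and $\tau(B)=1-\beta/2$. Keeping only the term $g=h$ in~\eqref{eq:dirichlet} shows that $\Delta_\rho(\nu)\geq2\nu(h)(\one-B)$. A unit eigenvector $v$ with eigenvalue at most $\nu(h)\beta/2$ thus satisfies
\[
\inner{v}{Bv}\geq1-\frac\beta4=\tau(B)+\frac\beta4 \, .
\]
By Theorem~\ref{thm:main} with $M=1$ and $\delta=\beta/4$, its eigenvalue exceeds $\gamma\beta/(64\ln(32/\beta))$.
\end{proof}

When $\nu$ is uniform on $C\cup C^{-1}$, the gap in $\rho$ is exactly $\beta$. The theorem says that one element of the class, together with expansion on tuples, is almost as effective as the whole class.

Gluck~\cite{Glu93,Glu95} proved that $|\chi(h)|/\chi(1)$ is at most an absolute constant less than $1$ whenever $\chi$ is a nontrivial irreducible character of a finite simple group of Lie type and $h\neq1$. In these groups, then, Theorem~\ref{thm:finite} covers all representations at once.

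\begin{corollary}\label{cor:lie}
There is an absolute constant $c>0$ with the following property. If $G$ is a finite simple group of Lie type and $h\neq1$, then in the notation of Theorem~\ref{thm:finite},
\[
\gap(\nu)\geq c\,\min\bigl\{\nu(h),\ \gap(\nu;C^w)\bigr\} \, .
\]
\end{corollary}

For a transvection in $\SL_n(\F_2)$ we have $|C|<4^n$. The hypothesis then concerns a graph with $2^{O(n^{3/2})}$ vertices, and the conclusion one with $\Theta(2^{n^2})$.

\section{The behavior of random unitaries}

Let $N$ be even, and write $\C^N=\C^2\otimes\C^{N/2}$. Put $Z=\diag(1,-1)\otimes\one$, and let $H=\{e^{i\theta Z}:\theta\in\mathbb{R}\}\leq\SU(N)$ be the group of rotations of the first qubit about one axis. Let $\pi_q$ be the representation $U\mapsto(U\otimes\overline U)^{\otimes q}$.

\begin{theorem}\label{thm:unitary}
Let $\nu$ be a symmetric probability measure on $\SU(N)$ that $\kappa$-dominates $H$ or a conjugate of $H$. Let $q=4\lceil6\sqrt{\ln N}\rceil$. Then
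\[
\gap(\nu)\geq\min\left\{\frac{\kappa}{12},\ \frac{\gap(\nu;\pi_q)}{1250}\right\} \, .
\]
\end{theorem}

For instance, suppose that a symmetric ensemble on $n$ qubits applies a uniformly random rotation to one given qubit with constant probability. Then its gap at design order $O(\sqrt n)$ determines its gap over all orders, up to a constant factor.

For the proof, fix a nontrivial irreducible $\rho$ of dimension $d$. Let $\dot\rho$ be its derivative, extended complex-linearly to $\mathfrak{sl}_N(\C)$. Then $X=\dot\rho(Z)$ is self-adjoint and nonzero, and $\Pi_H$ is the projection onto $\ker X$. We will majorize $\Pi_H$ by a polynomial in $X$, for which we need moment bounds that are uniform in $\rho$ and $N$. We obtain them by summation by parts, as in Stein's method for concentration~\cite{Cha07,MJCFT14}.

\begin{lemma}\label{lem:moments}
Let $\xi=X/\norm{X}_2$. Then $\tau(\xi^{2p})\leq2(2p-1)\,\tau(\xi^{2p-2})$ for every integer $p\geq1$. In particular, $\tau(\xi^4)\leq6$ and $\norm{\xi}_{2p}^2\leq4p$.
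\end{lemma}

\begin{proof}
Let $\{T_a\}$ be a basis of the traceless Hermitian matrices with $\tr T_aT_b=\delta_{ab}$, and put $R_a=\dot\rho(T_a)$. The Casimir operator $\sum_aR_a^2$ equals $\Omega\one$ for a scalar $\Omega>0$. The invariant quadratic form $T\mapsto\tau(\dot\rho(T)^2)$ is a multiple of $\tr T^2$, and summing over the basis determines the multiple. Thus
\begin{equation}\label{eq:variance}
\tau(X^2)=\frac{\Omega\tr Z^2}{N^2-1}\geq\frac\Omega N \, .
\end{equation}
The identities $\sum_aT_a^2=(N-1/N)\one$ and $\sum_aT_aZT_a=-Z/N$ give $\sum_a[T_a,[T_a,Z]]=2NZ$. Work in an orthonormal basis in which $X=\diag(x_1,\ldots,x_d)$. Then
\begin{align*}
2N\,\tau(X^{2p})&=\sum_a\tau\bigl([R_a,[R_a,X]]\,X^{2p-1}\bigr)=\sum_a\tau\bigl([R_a,X]\,[X^{2p-1},R_a]\bigr)\\
&=\frac1d\sum_{a,i,j}|(R_a)_{ij}|^2\,(x_i-x_j)\bigl(x_i^{2p-1}-x_j^{2p-1}\bigr) \, .
\end{align*}
The eigenvalues of $[Z,\cdot]$ are $0$ and $\pm2$, so $(R_a)_{ij}=0$ unless $|x_i-x_j|\leq2$. When $|x-y|\leq2$, convexity of $u\mapsto u^{2p-2}$ gives
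\[
(x-y)\bigl(x^{2p-1}-y^{2p-1}\bigr)\leq(x-y)^2\,(2p-1)\,\frac{x^{2p-2}+y^{2p-2}}2\leq2(2p-1)\bigl(x^{2p-2}+y^{2p-2}\bigr) \, .
\]
Since each $R_a$ is Hermitian and $\sum_{a,j}|(R_a)_{ij}|^2=\Omega$ for every $i$, we conclude that
\[
2N\,\tau(X^{2p})\leq4(2p-1)\,\Omega\,\tau(X^{2p-2}) \, .
\]
Together with~\eqref{eq:variance}, this is the stated recursion. The remaining claims follow from $\tau(\xi^2)=1$ and induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:unitary}]
Conjugating $\nu$ changes none of the gaps, so we may assume that it dominates $H$ itself. We may also assume that $\kappa$ and $\gamma=\gap(\nu;\pi_q)$ are positive. Set
\[
B=\left(\one-\frac{\xi^2}6\right)^2 \, .
\]
This is a nonnegative function of $X$ that equals $1$ at $0$, so $B\geq\Pi_H$. By Lemma~\ref{lem:moments},
\[
\tau(B)\leq1-\frac13+\frac6{36}=\frac56
\qquad\text{and}\qquad
\norm{B}_p\leq\left(1+\frac{\norm{\xi}_{4p}^2}6\right)^2\leq\left(1+\frac{4p}3\right)^2\leq6p^2 \, .
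\]
The space $V=\C\one+\dot\rho(\mathfrak{sl}_N(\C))$ is an equivariant image of $\pi_1\cong\C\oplus\mathfrak{sl}_N(\C)$. Hence $W=V^4$ contains $B$ and has dimension at most $D=N^8$. The integer $w=q/4$ is at least $2\sqrt{\ln D}$, and $W^w$ is an equivariant image of $\pi_q$, so $\gap(\nu;W^w)\geq\gamma$.

Let $v$ be a unit eigenvector of $\Delta_\rho(\nu)$ with eigenvalue at most $\kappa/12$. By domination,
\[
\inner{v}{Bv}\geq\inner{v}{\Pi_Hv}\geq\frac{11}{12}\geq\tau(B)+\frac1{12} \, .
\]
By Theorem~\ref{thm:main} with $M=6$ and $\delta=1/12$, the eigenvalue exceeds $\gamma/(192\ln576)>\gamma/1250$.
\end{proof}

Now let $U_1,U_2$ be independent and Haar-random, and let $\mu$ be uniform on $U_1^{\pm1},U_2^{\pm1}$. Bordenave and Collins~\cite{BC24} proved strong asymptotic freeness of $\pi_q(U_1)$ and $\pi_q(U_2)$, on the complement of the fixed vectors, for $q\leq c\ln N/\ln\ln N$, where $c>0$ is a constant. (See~\cite{MdlS24} for a larger range.) In particular, $\gap(\mu;\pi_q)\to1-\sqrt3/2$ in probability. Since $\pi_q$ is trivial on scalars, it does not matter whether the $U_i$ are drawn from $\mathsf U(N)$ or $\SU(N)$. For the $q$ of Theorem~\ref{thm:unitary} we therefore have
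\begin{equation}\label{eq:bc}
\Pr\bigl[\gap(\mu;\pi_q)\geq1/8\bigr]\to1\qquad\text{as $N\to\infty$.}
\end{equation}
We also use the theorem of Bourgain and Gamburd~\cite{BG12}: the uniform measure on a finite symmetric subset of $\SU(2)$ has a positive gap if the subset has algebraic entries and generates a dense subgroup. Fix a pair $g_1,g_2$ with algebraic entries generating a dense subgroup, such as the Hadamard and $\pi/8$ gates scaled to have determinant $1$.

\begin{corollary}\label{cor:haar}
There is a constant $c>0$, depending only on $g_1$ and $g_2$, such that both of the following hold with probability tending to $1$ as $N\to\infty$ through even values.
\begin{enumerate}
\item The uniform measure $\nu$ on $U_1$, $U_2$, $g_1\otimes\one$, $g_2\otimes\one$ and their inverses satisfies $\gap(\nu)\geq c$.
\item In every nontrivial irreducible representation $\rho$ of $\SU(N)$, if $v_1$ and $v_2$ are unit vectors with $\rho(U_i)v_i=v_i$, then $|\inner{v_1}{v_2}|\leq1-10^{-4}$.
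\end{enumerate}
\end{corollary}

\begin{proof}
Assume the event in~\eqref{eq:bc}. For statement 1, we have $\nu\geq\mu/2$, so $\gap(\nu;\pi_q)\geq1/16$. Moreover, $\nu$ $(\kappa_0/2)$-dominates $\SU(2)\otimes\one\geq H$, where $\kappa_0>0$ is the gap of $g_1^{\pm1},g_2^{\pm1}$ on $\SU(2)$. Theorem~\ref{thm:unitary} now applies.

For statement 2, almost surely the closure of the group generated by $U_i$ is a maximal torus. Let $\Pi_i$ be the projection onto its fixed vectors, which are the fixed vectors of $U_i$. Let $\nu'$ be the average of the Haar measures of the two tori, so that $\Delta_\rho(\nu')=\one-(\Pi_1+\Pi_2)/2$. Every maximal torus contains a conjugate of $H$, so $\nu'$ $(1/2)$-dominates such a conjugate.

In any representation, $\one-\bigl(\rho(U_i)+\rho(U_i)^{-1}\bigr)/2\leq2(\one-\Pi_i)$. Hence $\gap(\nu';\pi_q)\geq1/16$, and Theorem~\ref{thm:unitary} gives $\gap(\nu')\geq1/20000$. Therefore
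\[
1+|\inner{v_1}{v_2}|=\opnorm{v_1v_1^*+v_2v_2^*}\leq\opnorm{\Pi_1+\Pi_2}\leq2-10^{-4} \, .\qedhere
\]
\end{proof}

The obstruction found in~\cite{LMR15} is a vector fixed by all of the sampled elements. Statement 2, which involves only random elements, shows that in $\SU(N)$ the fixed spaces of two samples do not even come close to meeting.

\section{The behavior of random permutations}

Let $[n]_r$ be the set of $r$-tuples of distinct points of $\{1,\ldots,n\}$, and let $\rho_\lambda$ be the irreducible representation of $S_n$ indexed by the partition $\lambda$. By Young's rule, $\rho_\lambda$ occurs in $\C[[n]_r]$ exactly when $\lambda_1\geq n-r$. In this section $C$ is the class of transpositions. Each point of $C^w$ is fixed by a conjugate of $S_{n-2w}$, so
\begin{equation}\label{eq:tuples}
\gap(\nu;C^w)\geq\gap(\nu;[n]_r)\qquad\text{if $2w\leq r\leq n$.}
\end{equation}
By Frobenius' formula, the normalized character of $\rho_\lambda$ at a transposition is $\binom n2^{-1}\sum_i\bigl[\binom{\lambda_i}2-\binom{\lambda_i'}2\bigr]$, where $\lambda'$ is the conjugate partition. This is at most $(\lambda_1-1)/(n-1)$. The quantity $\beta$ of Theorem~\ref{thm:finite} therefore satisfies
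\begin{equation}\label{eq:frobenius}
\beta\geq1-\lambda_1/n \, .
\end{equation}
When $\lambda_1$ is close to $n$, one transposition gives too little bias. We then use the group of all permutations of a small subset. Its bias is so large that one round of averaging is enough.

\begin{theorem}\label{thm:sym}
Let $0<\eta\leq1$, and let $n$ be sufficiently large in terms of $\eta$. Let $4\leq r\leq n$, and let $I$ be a set of $m$ points, where $mr\geq n^{1+\eta}$. If a symmetric probability measure $\nu$ on $S_n$ $\kappa$-dominates $\Sym(I)$, then
\[
\gap(\nu)\geq\min\left\{\frac\kappa2,\ \frac\eta{20}\gap(\nu;[n]_r)\right\} \, .
\]
\end{theorem}

\begin{proof}
Let $\gamma=\gap(\nu;[n]_r)$. We may assume that $\gamma,\kappa>0$. The nontrivial representations with $\lambda_1\geq n-r$ have gap at least $\gamma$. So fix $\rho=\rho_\lambda$ with $\lambda_1<n-r$. By~\eqref{eq:frobenius}, $\beta\geq r/n$, and hence $m\beta\geq n^\eta$.

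For $x\in C$, let $Y_x=\one-\rho(x)$. Then $0\leq Y_x\leq2\cdot\one$ and $\tau(Y_x)=\beta$, so $0\leq\tau(Y_xY_y)\leq2\beta$ for all $x,y\in C$. Let $Y$ be the average of $Y_x$ over the transpositions in $\Sym(I)$, and set
\[
B=(\one-Y/\beta)^2 \, .
\]
Since $Y$ annihilates the vectors fixed by $\Sym(I)$, we have $B\geq\Pi_{\Sym(I)}$. Also $\opnorm{B}\leq4/\beta^2\leq n^2$.

To bound $\tau(B)$, let $\sigma$ be the common value of $\tau(Y_xY_y)$ for disjoint $x$ and $y$. The average of $Y_x$ over all of $C$ is the scalar $\beta$, so the average of $\tau(Y_xY_y)$ over $C^2$ is $\beta^2$. Two independent uniform transpositions of a $k$-element set share a point with probability at most $4/k$. Taking $k=n$ gives $(1-4/n)\sigma\leq\beta^2$. Taking $k=m$ gives $\tau(Y^2)\leq\sigma+8\beta/m$. For $n\geq8$ it follows that
\[
\tau(B)=\frac{\tau(Y^2)}{\beta^2}-1\leq\frac8n+\frac8{m\beta}\leq16n^{-\eta} \, .
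\]

Let $W$ be spanned by the operators $\rho(x)$ and $\rho(x)\rho(y)$ with $x,y\in C$. It contains $\one$ and $B$, and its dimension is at most $n^4$. Its constituents occur in $\C[C^2]$, so $\gap(\nu;W)\geq\gamma$ by~\eqref{eq:tuples}. With $t=5\ln n/\gamma$, Lemma~\ref{lem:sup} and~\eqref{eq:decay} give
\[
\opnorm{\M_t(B)}\leq\tau(B)+n^2\cdot n^{-5}\cdot n^2\leq17n^{-\eta} \, .
\]
Let $v$ be a unit eigenvector of $\Delta_\rho(\nu)$ with eigenvalue at most $\eta\gamma/20$. By Lemma~\ref{lem:jensen},
\[
\inner{v}{\Pi_{\Sym(I)}v}\leq\inner{v}{Bv}\leq n^{\eta/2}\cdot17n^{-\eta}<\frac12
\]
for large $n$. By domination, the eigenvalue then exceeds $\kappa/2$.
\end{proof}

Finally, let $a,b\in S_n$ be independent and uniform, and let $\mu$ be uniform on $a^{\pm1},b^{\pm1}$. Cassidy~\cite{Cas24} proved that there is an absolute constant $\alpha\in(0,1)$ such that $\gap(\mu;[n]_r)\geq 1-\sqrt3/2-o(1)$ with probability tending to $1$, where $r=\lfloor n^\alpha\rfloor$. Kassabov~\cite{Kas07} constructed symmetric subsets $T_m\subseteq S_m$ of bounded size whose uniform measures have gap bounded below by a positive constant. We view $T_m$ as permuting the first $m$ points.

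\begin{corollary}\label{cor:perm}
There is an absolute constant $c>0$ such that both of the following hold with probability tending to $1$ as $n\to\infty$.
\begin{enumerate}
\item Let $m=\lceil n^{1-\alpha/3}\rceil$. The uniform measure $\nu$ on the multiset consisting of $a^{\pm1}$, $b^{\pm1}$, and $T_m$ satisfies $\gap(\nu)\geq c$.
\item The uniform measure $\nu'$ on $a^{\pm1}$, $b^{\pm1}$, and the transposition $(1\,2)$ satisfies
\[
\gap(\nu';\rho_\lambda)\geq\frac{c\,\delta}{\ln(32/\delta)}\qquad\text{for all $0<\delta<1$ and all $\lambda$ with $\lambda_1\leq(1-\delta)n$.}
\]
\end{enumerate}
\end{corollary}

\begin{proof}
Both measures are at least a constant multiple of $\mu$. With probability tending to $1$, both therefore have constant gap on $[n]_r$ for $r=\lfloor n^\alpha\rfloor$. The measure $\nu$ dominates $S_m$ with a constant $\kappa$, and $mr\geq n^{1+\alpha/2}$ for large $n$. Statement 1 follows from Theorem~\ref{thm:sym} with $\eta=\alpha/2$.

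For statement 2, apply Theorem~\ref{thm:finite} with $h=(1\,2)$. Here $w=O(\sqrt{\log n})$, so~\eqref{eq:tuples} bounds $\gamma$ below by a constant. By~\eqref{eq:frobenius} we have $\beta\geq\delta$, and $\beta/\ln(32/\beta)$ is increasing on $(0,2]$.
\end{proof}

\end{document}
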